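# Nikodym-type sets in chaotic and analytic 3-manifolds have full dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sogge proved that Nikodym-type sets in a three-dimensional Riemannian manifold have Minkowski dimension at least $7/3$ if the curvature is chaotic. We show that they have Hausdorff dimension $3$. The same holds if the curvature is chaotic of any finite order, as it is for a generic metric, and for every real-analytic metric with no curvature hypothesis. The best exponents for the associated maximal function remain open.

## 1. Introduction

The purpose of this paper is to determine the dimension of Nikodym-type sets in the curved spaces studied by Sogge [S], and in two larger classes.

In Euclidean space these are the sets $\Omega$ for which a positive measure of points lie on line segments that are largely contained in $\Omega$. They can be null sets. In $\mathbb R^3$ their dimension is at least $7/3$ by Bourgain [B], at least $5/2$ by Wolff [W], and equal to $3$ by the theorem of Wang and Zahl [WZ].

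Now let $(M^3,g)$ be a smooth Riemannian manifold, and let $\alpha>0$ be less than half its injectivity radius.

**Definition 1.1.** Let $\mathcal F$ be a compact family of geodesic segments of length $\alpha$. We call $\Omega$ a *Nikodym-type set for $\mathcal F$* if the union of those $\gamma\in\mathcal F$ which meet $\Omega$ in a set of positive outer length has positive outer measure.

After localization, this includes all the sets considered in [S]. For constant curvature Sogge obtained the lower bound $5/2$, and Gao, Liu and Xi [GaLX] have since obtained $3$ by straightening the geodesics and applying [WZ]. For general smooth metrics the dimension can be $2$, as Minicozzi and Sogge [MS] showed. To exclude their examples Sogge introduced the *chaotic curvature* condition. Under it he bounded the Minkowski dimension below by $7/3$ when the geodesics lie almost entirely in $\Omega$, and by $9/4$ in general [S, Theorems 3.4 and 4.1].

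This condition was studied further in [DGGZ] and by Dai, Gong and Guo [DGG]. The latter showed that it cannot hold in all directions at once, and introduced versions of higher order. Guo, Liu and Xi [GuLX] obtained the Hausdorff bound $15/7$ for generic metrics. For a different class of curves Nadjimzadah [N1] reached $2.348\ldots$, and in [N2] he obtained full dimension for a dense set of curve families, assuming the Kakeya conjecture in all dimensions. A basic obstacle was identified in [GGNSZ]: the totally geodesic surfaces needed for the hairbrush argument exist only when the curves can be straightened.

We shall prove that Nikodym-type sets have Hausdorff dimension $3$ if $\mathcal F$ is chaotic of some finite order, or if the metric is real-analytic. Section 2 reduces this to a covering statement valid for every smooth metric. That statement is proved in Sections 3 and 4, apart from an estimate for cubic polynomials, which is proved in Section 5.

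The idea is to cover the geodesics by short planks, and to lengthen the planks gradually without increasing their total volume. While the geodesics in a plank look straight, the Wang–Zahl theorem does this. It may return thinner planks, however, and eventually the curvature becomes visible. At that point there are two possibilities. If the orientation of the planks changes quickly along the geodesics, we trade them for rounder ones. If it does not, the geodesics rescale to the curves $(t,y(t),y''(t))$ with $y$ cubic, and we need a projection theorem for these. For constant orientation such a theorem follows from Gan, Guo and Wang [GGW]. Our orientation is rough and depends on the curve, so we give a different proof, based on entropy.

The organization of tubes into convex sets comes from [WZ, GWZ], and the use of a model over short ranges of scales goes back to Pramanik and Seeger [PS]. Submodularity is used for projection theorems by Bénard, He and Zhang [BHZ]. We also use Córdoba's argument [C], and an entropy form of Guth's proof [G] of the multilinear Kakeya inequality of [BCT].

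## 2. Chaotic curvature and analytic metrics

A *frame* $f=(x;X_0,X_1,X_2)$ is an orthonormal basis of $T_xM^3$, with signs ignored. Put
$$Q(f)=\langle R(X_2,X_0)X_0,X_1\rangle,\qquad B(f)=\langle R(X_2,X_0)X_2,X_1\rangle .$$
In three dimensions $Q=\operatorname{Ric}(X_1,X_2)$. If $f_\psi$ is $f$ rotated through the angle $\psi$ about $X_1$, then
$$Q(f_\psi)=Q(f)\cos\psi+B(f)\sin\psi. \tag{2.1}$$

**Definition 2.1.** The family $\mathcal F$ is *chaotic of order $k$* if $\sum_{j\le k}|(d/dt)^jQ(f(t))|$ never vanishes when $f(t)$ is a parallel frame along some $\gamma\in\mathcal F$ with $X_0=\dot\gamma$.

The case $k=1$ is Sogge's condition [S, (3.1)]. Let $(\chi_E)^*_\delta(x)$ be the supremum of the averages of $\chi_E$ over the $\delta$-neighborhoods of the $\gamma\in\mathcal F$ containing $x$.

**Theorem 2.2.** *Suppose that $\mathcal F$ is chaotic of finite order, or that $(M^3,g)$ is real-analytic. Then for every $\varepsilon>0$ there are $p,C<\infty$ such that*
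$$|\{x:(\chi_E)^*_\delta(x)\ge\lambda\}|\le C\delta^{-\varepsilon}\lambda^{-p}|E|,\qquad 0<\delta,\lambda<1. \tag{2.2}$$

**Corollary 2.3.** *Under either hypothesis, every Nikodym-type set for $\mathcal F$ has Hausdorff dimension $3$.*

*Proof.* Cover $\Omega$ by small balls, $N_j$ of which have radius about $2^{-j}$. By pigeonholing there is a large $j$ such that $(\chi_E)^*_\delta\ge c/j^2$ on a set of measure at least $c/j^2$, where $\delta=2^{-j}$ and $E$ is the union of the triples of these $N_j$ balls. Then (2.2) gives $N_j\ge\delta^{-3+2\varepsilon}$. ∎

On a compact manifold, an open dense set of metrics is chaotic of order $6$ along all geodesics. Indeed, adding $t^jy_1y_2\,dt^2$ to the metric in Fermi coordinates changes $Q$ by a nonzero multiple of $t^j$. So the failure of Definition 2.1 imposes seven independent conditions on the six-dimensional frame bundle, and Thom's transversality theorem applies.

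To state the covering result we need some conventions. Fix a small $\varepsilon>0$. We work along a sequence $\delta\to0$ and take all limits along a fixed nonprincipal ultrafilter. From now on $A\lesssim B$ and $A=O(B)$ mean $|A|\le\delta^{-o(1)}B$, uniformly over the family being discussed, and $\approx$ means both inequalities. Exponents $C$ may depend on $\varepsilon$. A factor $L\ge1$ is *moderate* if $L\le\delta^{-c}$, with $c=c(\varepsilon)$ so small that all the powers $L^C$ below are less than $\delta^{-\varepsilon/10}$.

On a box of diameter $\delta^{\varepsilon/2}$, a smooth function agrees in $C^2$ with a polynomial of degree $d=d(\varepsilon)$, up to a negligible error $O(\delta^3)$. We treat such functions as polynomials. In particular, their suprema grow by $O(L^d)$ when the box is dilated by $L$, and the inequalities of Markov and Remez apply.

Let $z=(z_0,z_1,z_2)$ be the normal coordinates of a frame. The *plank* with this frame and with dimensions $(r,u,w)$ is
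$$P=\{|z_0|\le r,\ |z_1|\le u,\ |z_2|\le w\}.$$
Its *eccentricity* is $e=w/u$ and its *slope* is $\theta=w/r$. We require $\delta\lesssim u\le w$ and $r,\theta\lesssim\delta^\varepsilon$, although exceeding the last two bounds by a moderate factor is harmless. Write $\Sigma=\{z_1=0\}$, and let $LP$ be the dilate of $P$. Let $LP^\flat$ be the set of frames based in $LP$ with
$$|dz_1(X_0)|\le Lu/r,\qquad |dz_2(X_0)|\le L\theta,\qquad |dz_1(X_2)|\le L/e .$$
Finally put
$$q(P)=\sup_{P^\flat}|Q|,\qquad D(P)=r+er^2q(P).$$
We call $P$ *admissible* if $D(P)\lesssim1$. Lemma 2.5 will show that this means $\Sigma$ is totally geodesic to within the thickness of $P$.

Given a finite family $\mathcal G$ of unit speed geodesics in a fixed compact set, we equip $\mathcal G\times[0,\alpha]$ with normalized counting measure times length. A *portion* is a subset of measure $\gtrsim1$. A pair $(\gamma,t)$ *lies in* $P$ if $\gamma([t-r,t+r])\subset O(1)P$.

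**Proposition 2.4.** *Let $g$ be any smooth metric and $E$ a union of $\delta$-cubes. Suppose that the pairs with $\gamma(t)\in E$ form a portion. Then there are admissible planks of length $r=\delta^\varepsilon$, with common dimensions and total volume $\lesssim\delta^{-8\varepsilon}|E|$, such that the pairs lying in them form a portion.*

Before deducing the theorem we record the geometry of planks, in the rescaled coordinates $(T,Y_1,Y_2)=(z_0/r,z_1/u,z_2/w)$. For a symmetric matrix $S(T,Y_2)$ indexed by $\{0,2\}$, set
$$\operatorname{curl}S(T,Y_2,m)=(\partial_2S_{00}-\partial_0S_{02})+m(\partial_2S_{02}-\partial_0S_{22}).$$
The *tangent frame* $f_{T,Y_2,m}$ is based at $(T,0,Y_2)$, has $X_1$ normal to $\Sigma$, and has $X_0$ of slope $dY_2/dT=m$. Every frame of $P^\flat$ is within $O(1/e)$ of a tangent frame.

**Lemma 2.5.** *There is a polynomial matrix $S$ such that, in the rescaled coordinates on a moderate dilate $LP$, we have $\Gamma^1_{jk}=-S_{jk}+O(Lr)$ for $j,k\in\{0,2\}$, while all other Christoffel symbols are $O(Lr)$. On $P$,*
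$$\operatorname{curl}S=-er^2Q(f_{T,Y_2,m})+O(\delta^\varepsilon\|S\|+r),\qquad \|S\|+r\approx D(P). \tag{2.3}$$

*Proof.* Rescaling multiplies $\Gamma^i_{jk}$ by $s_js_k/s_i$, where $s=(r,u,w)$. This factor is at most $r$, except for $\Gamma^2_{00}$ and for $\Gamma^1_{jk}$ with $j,k\in\{0,2\}$. The former vanishes on the axis, so it is $O(Lw)$ before rescaling. The latter differ by $O(Lu)$ before rescaling from their values on $\Sigma$, and we let $-S$ be the rescaled Taylor polynomial of these values.

In the formula for $dY_1(R(\partial_2,\partial_0)(\partial_0+m\partial_2))$, each product of Christoffel symbols has a factor $O(r)$. This gives the first part of (2.3).

In normal coordinates $S(Z)(Z,Z)=0$, where $Z=(T,Y_2)$. If such a polynomial matrix has zero curl, it is the Hessian of a polynomial that is affine on rays, so it vanishes. By finite dimensionality $\|S\|\lesssim\|\operatorname{curl}S\|$, and the second part follows. ∎

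Thus geodesics with rescaled slopes $O(L)$ satisfy
$$Y_1''=S(v,v)+O(L^Cr),\qquad Y_2''=O(L^Cr),\qquad v=(1,Y_2'). \tag{2.4}$$
The equations of parallel transport have the same triangular form. So if $P$ is admissible, a frame of $LP^\flat$ transported along its own geodesic for time $Lr$ stays in $O(L^C)P^\flat$.

If $(\gamma,t)$ lies in an admissible $P$, interpolation in the geodesic equation shows that $\gamma$ has rescaled slopes $O(1)$. Let $f_P(\gamma,t)\in O(1)P^\flat$ be the frame with $X_0=\dot\gamma(t)$ and $dz_1(X_2)=0$, and call its vector $X_1$ the *normal* $\nu_P(\gamma,t)$. Over times $O(r)$ this normal is parallel up to an angle $O(1/e)$.

We shall often use the following observation.

**(G)** Suppose that the frame of another plank $\tilde P$ is close to that of $P$. Then $\tilde\Sigma$ is a polynomial graph $Y_1=G(T,Y_2)$. It contains the geodesics tangent to it at the center of $\tilde P$, and those which stay in $\tilde P$ sweep out a fixed fraction of $\tilde\Sigma\cap\tilde P$. Hence, for any polynomial $H$, a bound for $G-H$ along these geodesics extends to $\tilde\Sigma\cap\tilde P$, with the corresponding Markov bounds for its derivatives.

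**Lemma 2.6.** *Let $P$ be admissible and $L$ moderate. Let $\tilde P$ have the same dimensions as $P$ and its frame in $LP^\flat$. Then the transition map between the two rescaled charts, and its inverse, have derivatives $O(L^C)$ over $LP$. Each of $P^\flat,\tilde P^\flat$ lies in the $O(L^C)$-dilate of the other, and $D(\tilde P)\lesssim L^CD(P)$.*

*Proof.* The unscaled transition map has bounded derivatives. So the only bounds requiring proof are
$$\partial_0\tilde z_2=O(L^C\theta),\qquad \partial_2\tilde z_1=O(L^C/e),\qquad \partial_0\tilde z_1=O(L^Cu/r).$$
The first holds because $\tilde z_2$ vanishes on the axis of $\tilde P$.

Suppose $e\le r^{-1/2}$. The second bound holds at the center, and derivatives vary by $O(Lr)$. The third then holds on the axis, where $\tilde z_1=0$, and elsewhere because $w\le u/r$.

If $e>r^{-1/2}$, then (2.4) and (G) give $G=O(L^C)$. Since $\tilde z_1$ is a bounded smooth multiple of $z_1-uG$, both bounds follow.

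The rescaled Jacobian is $\approx1$, which bounds the inverse. The inclusions follow, and the last assertion comes from the polynomial growth of $Q$ on tangent frames. ∎

In particular we may *recenter* $P$ at any $f_P(\gamma,t)$. Also, from any family of admissible planks with common dimensions, choose a maximal subfamily $\mathcal O$ whose sets $O^\flat$ are disjoint. Lemma 2.6 and a comparison of volumes in the frame bundle give the following.

**(V)** Every member of the family has its frame in $O(1)O^\flat$ for some $O\in\mathcal O$. No frame lies in more than $O(L^C)$ of the sets $LO^\flat$.

*Proof of Theorem 2.2.* The level set is bounded, and it is empty unless $|E|\ge c\lambda\delta^2$. So for each $\eta>0$, (2.2) holds in the range $\lambda\le\delta^\eta$ if $p$ is large. It therefore suffices to show that the level set has measure $\lesssim|E|$ along any sequence with $\lambda\gtrsim1$.

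We may replace $E$ by the union of the $\delta$-cubes in which it has density at least $c\lambda$. Take a maximal $\delta$-separated subset of the level set, and let $\mathcal G$ consist of one witnessing geodesic for each of its points. Apply Proposition 2.4. We claim that the geodesics having a pair in a given plank $P$ all lie in a region of volume
$$\lesssim r^{-C_0}uw \tag{2.5}$$
and thickness $\gtrsim\delta$, with $C_0$ independent of $\varepsilon$. If so, the pairs lying in $P$ have measure $\lesssim r^{-C_0}|P|/(\delta^3\#\mathcal G)$. Summing gives $\delta^3\#\mathcal G\lesssim\delta^{-(C_0+8)\varepsilon}|E|$, which suffices because $\varepsilon$ is arbitrary.

These geodesics stay within $O(\theta)$ of the axis of $P$. In the chaotic case, Taylor's formula and compactness show that $|Q|\ge cr^k$ somewhere along the parallel transport of $f_P(\gamma,t)$ over $[t-r,t+r]$. Admissibility gives $e\lesssim r^{-k-2}$, so $\theta^2\lesssim r^{-k-4}uw$. This is (2.5).

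In the analytic case we use a doubling inequality. Let $\Phi(\zeta,X)$ be analytic near $\Lambda\times[-1,1]^3$, with $\Lambda$ compact and subanalytic. Then
$$\sup_{|X|_\infty\le1}|\Phi(\zeta,X)|\le C_1\rho^{-C_1}\sup_{|X|_\infty\le\rho}|\Phi(\zeta,X)|,\qquad \zeta\in\Lambda. \tag{2.6}$$
Indeed, along an analytic arc $\zeta(\tau)$ we have $\Phi\equiv0$, or $\Phi=\tau^n(\Phi_0(X)+o(1))$ with $\Phi_0\not\equiv0$. So for fixed $\rho$ the ratio of the two suprema is bounded along every arc, and hence on $\Lambda$ by curve selection. Its supremum over $\Lambda$ is a globally subanalytic function of $\rho$, so it is polynomially bounded (see [DM]).

In the normal coordinates of $P$ the geodesic equation gives
$$|z_1''-a(z_0,z_2,z_2')|\le C(|z_1|+|z_1'|),$$
where $a$ is analytic in its arguments and in the frame. By Lemma 2.5, $|a|\lesssim u/r^2$ when $|z_0|\le r$, $|z_2|\lesssim r\theta$ and $|z_2'|\lesssim\theta$. Apply (2.6) to $a(z_0,\theta X_1,\theta X_2)$, with the frame and $\theta$ as parameters. It gives $|a|\lesssim r^{-C_1-2}u$ along the whole of each geodesic in question. By Gronwall's inequality $|z_1|\lesssim r^{-C_1-2}u$, while $|z_2|\lesssim\theta$. This is (2.5). ∎

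## 3. Nearly flat planks

A *cover* $\mathcal P$ of a portion $Z$ is a family of admissible planks with common dimensions, together with an assignment to each $(\gamma,t)\in Z$ of a plank $P(\gamma,t)$ in which it lies. Its *cost* is
$$\operatorname{cost}\mathcal P=\#\mathcal P\cdot ruw\cdot e^\varepsilon .$$
Let $K=\delta^{-\kappa}$, with $\kappa>0$ and $Kr\lesssim\delta^\varepsilon$. A *$K$-descendant* of $\mathcal P$ is a cover of a portion of $Z$ with
$$r'=Kr,\qquad u'\gtrsim u,\qquad \theta'\lesssim K^{-\varepsilon}\theta .$$
Let $\sigma$ be the infimum of the $\sigma'$ such that every cover has, for every such $K$, a $K$-descendant of cost $\lesssim K^{\sigma'}\operatorname{cost}\mathcal P$. Descendants of descendants are descendants. So $\sigma$ is unchanged if we consider only $\kappa\le\kappa_0(\varepsilon)$, and we may assume that all the powers $K^C$ below are moderate.

**Proposition 3.1.** $\sigma\le4\varepsilon$.

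This implies Proposition 2.4. The pairs with $\gamma(t)$ in a given $\delta$-cube lie in $O(\delta^{-2\varepsilon})$ planks of dimensions $(\delta^{1-\varepsilon},\delta,\delta)$. These are admissible, and they form a cover of cost $\lesssim\delta^{-3\varepsilon}|E|$. It has a descendant of length $\delta^\varepsilon$ and cost $\lesssim\delta^{-8\varepsilon}|E|$.

The proof of Proposition 3.1 occupies this section and the next. We use three elementary operations.

*Thickening.* Increasing $u$ to $u'\le w$ gives a plank with $D\lesssim(u/u')D(P)+r$.

*Subdividing.* Let $1/\rho$ be moderate. If $u\le\rho w$, the geodesics in $P$ with $(Y_2(0),Y_2'(0))$ in a square of side $\rho$ lie in one admissible plank of dimensions $(r,u,\rho w)$. This follows from (2.4) and recentering. If $u>\rho w$, then $D(P)\lesssim r$, so the geodesics are essentially straight and we use round planks of radius $\rho w$. In either case the cost grows by a factor $O(\rho^{-2})$. Thus the condition $\theta'\lesssim\theta$ can be upgraded to $\theta'\lesssim K^{-\varepsilon}\theta$ at the price $K^{2\varepsilon}$.

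*Lengthening.* Let $P^K$ have the frame of $P$ and dimensions $(Kr,\min(K^Cu,Kw),Kw)$. If $C$ is large, polynomial growth shows that $P^K$ is admissible, and (2.4) shows that pairs lying in $P$ lie in $P^K$. The cost grows by a bounded power of $K$, so $\sigma\le C$.

The next lemma compares two covers.

**Lemma 3.2.** *Let $\mathcal P,\mathcal P'$ be covers of $Z$ with the same length, and with $u\lesssim u'$ and $w'\lesssim w$. Let $\psi$ be the angle between the two assigned normals. Then there is a portion on which $\max(u',\psi w')\approx A$ for a fixed $A$, and which has covers $\mathcal P_+$, $\mathcal P_\cap$ of dimensions $(r,A,w)$ and $(r,u,u'w'/A)$ with*
$$\operatorname{cost}\mathcal P_+\cdot\operatorname{cost}\mathcal P_\cap\lesssim(u'/A)^{2\varepsilon}\operatorname{cost}\mathcal P\cdot\operatorname{cost}\mathcal P'. \tag{3.1}$$
*Their planks satisfy $D\lesssim u/A+r$ and $D\lesssim u'w'/(Aw)+r$, respectively.*

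*Proof.* Pigeonhole $A$, and join $P$ to $P'$ if both are assigned to a common pair. Recenter both at that pair. Their normal coordinates then differ by a rotation through $\psi$ about the axis. Hence $P'$ lies in an $O(1)$-dilate of the thickening $P_+$ of $P$ to thickness $A$. Likewise $O(1)P\cap O(1)P'$ lies in an $O(1)$-dilate of the plank obtained from the recentered $P$ by reducing its width to $u'w'/A$. The bounds for $D$ follow.

Pass to a portion on which every assigned $P'$ has about $n$ neighbors. The intersections give $\#\mathcal P_\cap\lesssim n\,\#\mathcal P'$. A random subset of $\mathcal P$ of density $O(1/n)$ contains a neighbor of the assigned $P'$ for most pairs. Its thickenings give $\#\mathcal P_+\lesssim\#\mathcal P/n$. Multiplying gives (3.1). ∎

We now state the Wang–Zahl theorem [WZ], in the form of [GWZ, Theorem 1.1].

*For each $\beta>0$ there is $\eta>0$ such that the following holds for small $\delta$. Let $\mathbb T$ be a set of $\delta$-tubes in $\mathbb R^3$ with $\sum_{T\subset W}|T|\le\delta^{-\eta}|W|$ for every convex $W$. If $Y(T)\subset T$ and $|Y(T)|\ge\delta^\eta|T|$, then $|\bigcup Y(T)|\ge\delta^\beta\sum|T|$.*

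We need the following consequence, in which $\delta_1$ is a positive power of $\delta$.

**(K)** Given a probability measure on $\delta_1$-tubes, each having a fraction $\gtrsim1$ of its volume in a set $E_1$, there are convex sets of total volume $\lesssim|E_1|$ that contain half of the tubes.

To see this, put $\Delta=\delta^\beta/|E_1|$. Successively remove the tubes in any convex $W$ that contains remaining mass at least $\Delta|W|$. The sets used have total volume at most $1/\Delta$. Suppose half the mass survives, and sample $1/(\Delta\delta_1^2)$ surviving tubes at random. Chernoff's inequality, applied to a net of boxes, gives $\sum_{T\subset W}|T|\lesssim|W|$ for all convex $W$. Then $|E_1|\gtrsim1/\Delta$, which is false. Letting $\beta\to0$ slowly proves (K).

**Lemma 3.3.** *If every plank of $\mathcal P$ has $D(P)\le K^{-d-4}$, then $\mathcal P$ has a $K$-descendant of cost $\lesssim K^{3\varepsilon}\operatorname{cost}\mathcal P$.*

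*Proof.* By subdividing, it suffices to obtain $\theta'\lesssim\theta$ with $K^\varepsilon$ in place of $K^{3\varepsilon}$. Divide $[0,\alpha]$ into intervals $J$ of length $Kr$. We may assume that $Z$ has density $\gtrsim1$ in each $\{\gamma\}\times J$ that it meets. Let $\Lambda=K^{C_2/\varepsilon}$ with $C_2$ large. Call $(\gamma,J)$ *unstable* if two of its assigned normals, compared by parallel transport, make an angle greater than $\Lambda/e$.

Suppose first that the unstable $(\gamma,J)$ carry a portion. Lengthening the two planks concerned gives two covers of length $Kr$, whose normals make an angle $\gtrsim\Lambda/e$. By Lemma 3.2, one of $\mathcal P_+,\mathcal P_\cap$ has cost $\lesssim K^C\Lambda^{-\varepsilon}\operatorname{cost}\mathcal P$. This suffices if $C_2$ is large.

We may therefore assume that every $(\gamma,J)$ is stable. For each, take a plank with one of its frames $f_P(\gamma,t)$ and with dimensions
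$$(Kr,U,Kw),\qquad U=\min(\Lambda_1u,Kw),\quad\Lambda_1=K^C\Lambda .$$
Apply (V), and assign $(\gamma,J)$ to a plank $O\in\mathcal O$. By stability and Lemma 2.6, each $P\in\mathcal P$ used in $O$ has its frame in $O(1)O^\flat$. So each $P$ is used in $O(1)$ of the planks $O$.

Fix $O$ and work in its normal coordinates. Polynomial growth gives
$$U\,D(O)\lesssim K^{d+3}D(P)u+KrU\lesssim u. \tag{3.2}$$
Put $v=\max(u,\Lambda_1^{-C}w)$ with $C$ large. By (2.4) and (3.2), the geodesics in $O$ are straight lines up to errors $O(u)$ in $z_1$ and $O(v)$ in $z_2$. By Lemma 2.6, displacing $\gamma(t)$ by these amounts keeps it in $O(1)P(\gamma,t)$.

Consider the tubes of cross-section $u\times v$ about these lines. Each has a fraction $\gtrsim1$ of its volume in the union of the dilated planks used in $O$. After a linear change of variables, (K) gives convex sets $W$ containing half of them. Their total volume, summed over $\mathcal O$, is $\lesssim\sum|P|$.

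The transverse differences of the lines in one $W$ lie in a symmetric convex set of area $\lesssim|W|/(Kr)$. We may take this set to contain the $u\times v$ rectangle and to lie in an $O(1)$-dilate of the $U\times Kw$ rectangle. It is comparable to a rectangle $\mathcal R$ with sides $u\lesssim u'\le w'\lesssim Kw$. Let $P'$ be the plank of dimensions $(Kr,u',w')$ centered on one of the geodesics in $W$, with $\Sigma'$ tangent to the long side of $\mathcal R$. We claim that $P'$ is admissible and that these geodesics lie in it.

If $w'/u'\le r^{-1/2}$, admissibility is automatic, and changing coordinates introduces errors $O(Krw')\le u'$. Otherwise the long side of $\mathcal R$ makes a small angle $O(U/w')$ with the $z_2$-axis. The geodesics generating $\Sigma'$ are straight up to errors in $O(1)\mathcal R$. By (G), $\Sigma'$ is then within $O(u')$ of a plane, which gives the containment. Moreover, the frames of $P'^\flat$ are within $O(U/w')$ of $O(1)O^\flat$, so (3.2) gives
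$$D(P')\lesssim Kr+(w'/u')(Kr)^2\big(q(O)+U/w'\big)\lesssim1 .$$

Finally, pigeonhole the dimensions of the $P'$. The volume has not increased, and the eccentricity has grown by at most $O(K)$. ∎

## 4. Critically curved planks

The remaining case rests on the following estimate, whose proof we postpone to Section 5.

**Proposition 4.1.** *For every $\varepsilon>0$ there is $\eta_0>0$ such that the following holds for large $K$. Let $\mathcal B$ be a set of triples $(t,y_0,\varphi_0)$, where $t\in K^{-1}\mathbb Z\cap[-1,1]$, $y_0$ is a cubic polynomial and $|\varphi_0|\le K^{\eta_0}$. Let $X$ be a finite set of cubics with coefficients at most $K^{\eta_0}$. Suppose that for each $y\in X$ there are at least $K^{1-\eta_0}$ times $t$, each with a triple $(t,y_0,\varphi(y,t))\in\mathcal B$, such that*
$$|(y-y_0)-\varphi(y,t)(y-y_0)''|\le K^{\eta_0-3}\quad\text{on }[t-K^{-1},t+K^{-1}],$$
*and such that any two of these times satisfy*
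$$|\varphi(y,t)-\varphi(y,t')|\le K^{\eta_0}|t-t'|^2. \tag{4.1}$$
*Then $X$ can be covered by balls of radii $\rho_i\in[K^{-3},1]$ with $\sum\rho_i^2\le K^{\varepsilon-5}\#\mathcal B$.*

*Proof of Proposition 3.1.* Suppose that $\sigma>4\varepsilon$. Let $N$ be a large multiple of $4$, and put $\eta=1/N$. There are a cover $\mathcal P_0$ and a $K$ such that no $K$-descendant has cost $\lesssim K^{\sigma-\eta}\operatorname{cost}\mathcal P_0$. Write $A\lessapprox B$ for $A\lesssim K^{C\eta}B$, with $C$ independent of $N$.

Consider any cover $\mathcal P$ of a portion of $Z$ with length $K^sr_0$, $0\le s\le1$, thickness $\gtrsim u_0$ and slope $\lessapprox K^{-\varepsilon s}\theta_0$. We can subdivide it and then take a $K^{1-s}$-descendant. It follows that
$$\operatorname{cost}\mathcal P\gtrapprox K^{\sigma s}\operatorname{cost}\mathcal P_0. \tag{4.2}$$
Call $\mathcal P$ *tight* if the reverse inequality also holds.

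Taking successive $K^\eta$-descendants gives tight covers $\mathcal P_i$ of lengths $r_i=K^{i\eta}r_0$, for $i\le n=N/2$. We replace $Z$ by the last portion, and we shall refine it finitely many more times. We may use nested partitions of $[0,\alpha]$ into intervals of length $\approx r_i$, and suppose that $P_i(\gamma,t)$ depends only on $\gamma$ and the interval containing $t$. Let $\nu_i(\gamma,t)$ be its normal.

*Step 1: tight covers are critically curved.* Consider a tight cover with $s\le3/4$, and put $K_2=K^{C'\eta}$. If its planks with $D\le K_2^{-d-4}$ covered a portion, Lemma 3.3 and (4.2) would give $K_2^\sigma\lessapprox K_2^{3\varepsilon}$. This is false for large $C'$. So we may assume that $D\gtrapprox1$ for all its planks. In particular,
$$q_i\lessapprox q(P)\lesssim q_i\quad\text{for }P\in\mathcal P_i,\qquad\text{where } q_i=1/(e_ir_i^2).$$

*Step 2: consecutive covers are comparable.* Lengthen $\mathcal P_i$ by $K^\eta$, and thicken $\mathcal P_{i+1}$ by at most $K^{C\eta}$ so that Lemma 3.2 applies. By (3.1) and (4.2), both $\mathcal P_+$ and $\mathcal P_\cap$ are tight. Step 1 then gives $u/A\gtrapprox1$ and $u'w'/(Aw)\gtrapprox1$. Hence, after refining $Z$,
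$$u_{i+1}\lessapprox u_i,\qquad w_{i+1}\gtrapprox w_i,\qquad \angle(\nu_i,\nu_{i+1})\lessapprox1/e_i. \tag{4.3}$$
Thus the dimensions of all the $\mathcal P_i$ agree up to factors $K^C$, and all the $\nu_i$ agree up to an angle $K^C/e_0$. An error of size $K^C/e_0=K^Cr_0^2q_0$ in $Q$ or $B$ is negligible compared with every $q_i$. We omit such errors from now on.

*Step 3: the curvature has its full size at a typical pair.* On each interval $J$ of length $r_n$, let $f(\gamma,t)$ be a parallel frame which equals $f_{P_n}(\gamma,t)$ at one point. On $Z$ it is within $K^C/e_0$ of each $f_{P_i}(\gamma,t)$.

The *fan* of $P\in\mathcal P_i$ consists of the tangent frames $f_{0,b,m}$, $|b|,|m|\lesssim1$, transported along their geodesics for times $|s|\lesssim r_n$. Let $\Phi$ be $Q$ or $B$. Its restriction to the fan is a polynomial $\Phi_P(b,m,s/r_n)$. If $P$ is assigned to $(\gamma,t)$, then $f(\gamma,\cdot)$ is within $K^C/e_0$ of the member of the fan with $(b,m)=(Y_2(0),Y_2'(0))$. We claim that, after refining $Z$,
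$$|\Phi(f(\gamma,t))|\gtrapprox\|\Phi_P\|. \tag{4.4}$$

Let $p(b,m)$ be the coefficient of largest norm in the expansion of $\Phi_P$ in powers of $s/r_n$. On every square of side $\rho$ we have $\sup|p|\gtrsim\rho^d\|p\|$. So each such square meeting $\{|p|\le\rho^{d+1}\|p\|\}$ also meets the algebraic curve bounding this set, and $O(1/\rho)$ squares cover the set. By subdividing, the pairs with $(b,m)$ in this set are covered at cost $\lesssim\rho^\varepsilon\operatorname{cost}\mathcal P_i$. Take $\rho=K^{-C'\eta}$ with $C'$ large. By (4.2) these pairs do not form a portion.

For the other pairs, $\sup_J|\Phi(f(\gamma,\cdot))|\gtrapprox\|\Phi_P\|$. By Remez's inequality, $|\Phi(f(\gamma,t))|$ is at least $K^{-\eta}$ times this supremum outside a fraction $O(K^{-\eta/d})$ of $J$. The exceptional pairs do not form a portion, and (4.4) follows.

Taking $\Phi=Q$ gives
$$q_i\lessapprox q(P)\lesssim\|Q_P\|\lessapprox|Q(f(\gamma,t))|\lesssim q_i .$$
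So all the $q_i$, and $|Q(f(\gamma,t))|$, equal $q:=q_0$ up to factors $K^{C\eta}$.

For $P\in\mathcal P_0$, taking $\Phi=B$ and using (2.1) gives $\theta_0\|B_P\|\lessapprox q$. The fan stays within $K^C/e_0$ of the tangent frames, and its base points fill a fixed fraction of the box in (4.5). Using (2.1) again, we get
$$|Q|\lessapprox q\quad\text{on tangent frames of }P\text{ with }|z_0|\lesssim r_n,\ |z_2|\lesssim\theta_0r_n,\ |dz_2/dz_0|\lesssim\theta_0. \tag{4.5}$$

Now put $j=N/4$. Keep only every other interval at each scale, so that times of $Z$ less than $r_l$ apart lie in the same interval of length $r_l$. On that interval $\nu_l$ is parallel up to $O(1/e_l)$, and (4.3) gives $\angle(\nu_j,\nu_l)\lessapprox qr_l^2$ for $l\ge j$. Therefore, comparing by parallel transport,
$$\angle\big(\nu_j(\gamma,t),\nu_j(\gamma,t')\big)\lessapprox q\,(|t-t'|+r_j)^2,\qquad |t-t'|<r_n. \tag{4.6}$$

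*Step 4: passage to cubics.* Let $K_1=K^\lambda$, where $\lambda\in[\varepsilon/200,\varepsilon/100]$ is a multiple of $\eta$. For each $\gamma$ and each interval of length $R=K_1r_j$ meeting $Z$, take a plank with one of the frames $f_{P_j}(\gamma,t)$ and with dimensions
$$(R,U,W)=(K_1r_j,\ K^{C\eta}K_1^3u_j,\ K_1w_j).$$
Its slope is $\theta_j\lesssim K^{-\varepsilon/4}\theta_0$. By Lemma 2.6, its tangent frames are within $K^C/e_0$ of a part of the box (4.5) of relative diameter $O(K^{-\varepsilon/4})$. By Markov's inequality, $Q$ is constant on them up to a relative error $O(K^{-\varepsilon/5})$. So the plank is admissible if $C$ is large.

Apply (V) to obtain a family $\mathcal O$. Dilate its members by a factor $O(1)$ so that they contain the segments assigned to them. By (4.6), each $P\in\mathcal P_j$ is used in $\lessapprox1$ of them.

Fix $O\in\mathcal O$, and ignore errors $O(K_1^{-10})$. By (2.3), $\operatorname{curl}S$ is a constant $c$ with $1\lessapprox|c|\lesssim1$. Hence $S=\operatorname{diag}(cY_2,0)+\operatorname{Hess}G$ for a polynomial $G=O(1)$. Put $y=Y_1-G$. In the coordinates $(T,y,Y_2)$ the only nonzero Christoffel symbol is $\Gamma^y_{00}=-cY_2$. Thus each geodesic has the form
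$$y=y_\gamma(T),\qquad cY_2=y_\gamma''(T),$$
with $y_\gamma$ a cubic.

The plane orthogonal to $\nu_j(\gamma,t)$ meets $dT=0$ in a line $dy=\varphi(\gamma,t)\,c\,dY_2$, where $|\varphi|\lessapprox1$. Parallel transport preserves $\varphi$. So (4.6) becomes
$$|\varphi(\gamma,t)-\varphi(\gamma,t')|\lessapprox(|T-T'|+K_1^{-1})^2 .$$

Let $P\in\mathcal P_j$ be used in $O$. Recenter it at one of its pairs $(\gamma_0,t_0)$, with values $T_0$ and $\varphi_0$. For the geodesics generating its surface $\Sigma$, the difference $\Delta=y_\gamma-y_{\gamma_0}$ satisfies
$$\Delta-\varphi_0\Delta''=\Delta'''(T-T_0)^3/6. \tag{4.7}$$
This is $O(K_1^{-3})$ on $P$. By (G), every pair $(\gamma,t)$ assigned to $P$ has $|\Delta-\varphi_0\Delta''|\lessapprox K_1^{-3}$ for $|T-T_0|\lesssim K_1^{-1}$, and $|\varphi(\gamma,t)-\varphi_0|\lessapprox K_1^{-2}$.

If $N$ is large, Proposition 4.1 therefore applies at scale $K_1$, with one triple for each such $P$. Take one of the resulting balls, of radius $\rho$. By (4.7) with $\varphi_0=0$, and (G), its geodesics lie in a plank of dimensions $(R,K^{C\eta}\rho U,K^{C\eta}\rho W)$ centered on one of them. This plank is admissible, since it has the length and eccentricity of $O$ and essentially the same value of $Q$. Its thickness is at least $u_j$ and its slope is $\lessapprox\theta_j$.

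Since $RUW\lessapprox K_1^5r_ju_jw_j$, summing over $\mathcal O$ and pigeonholing $\rho$ gives a cover of cost $\lessapprox K_1^\varepsilon\operatorname{cost}\mathcal P_j$. After subdividing, (4.2) yields $K_1^\sigma\lessapprox K_1^{3\varepsilon}$. This is false for large $N$. ∎

## 5. The cubic model

We shall deduce Proposition 4.1 from a lemma about functions of five real variables. For $a=(a_0,\dots,a_3)$, call the differences $g_j=a_j-a_{j+1}$ its *gaps*. Let $\mathcal D$ be the set of $(a,\ell)$ with
$$a\in[0,3]^4,\qquad 0\le g_j\le1,\qquad g_1+\max(g_0,g_2)\le\ell\le2 .$$
Write $V=(3,2,1,0)$ and $\mathbf 1=(1,1,1,1)$, and let $\mathbf e_j$ be the coordinate vectors. Let $\mathcal H$ be the class of functions $h$ on $\mathcal D$, with a fixed large Lipschitz constant, that have the following four properties.

**(H1)** If $a\le a'$, then $0\le h(a',\ell)-h(a,\ell)\le\sum(a_j'-a_j)$.

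**(H2)** We have $h(z\vee z')+h(z\wedge z')\le h(z)+h(z')$ whenever all four points lie in $\mathcal D$. Here $\vee$ and $\wedge$ are the coordinatewise maximum and minimum.

**(H3)** Suppose that $j\in\{0,2\}$, $g_j=s$, and the other gaps are at most $s-3\kappa$. Then, with $\ell=2s-2\kappa$,
$$h(a,\ell)\ge\min_{0\le v\le\kappa}\big[h(a^v,\ell)+\kappa-v\big],\qquad a^v=a-(\kappa-v)\mathbf e_j+v\,\mathbf e_{j+1}.$$

**(H4)** Suppose that $j\in\{0,1\}$, $g_j=g_{j+1}=s$, and the other gap is at most $s-3\kappa$. Then, with $\ell=2s-2\kappa$,
$$h(a,2s)-h(a^{(2)},2s)+h(a^{(2)},\ell)\ge\frac13\sum_{i=0}^2h(a^{(i)},\ell),$$
where $a^{(i)}=a-\kappa(2\mathbf e_j+\mathbf e_{j+1})+i\kappa(\mathbf e_j+\mathbf e_{j+1}+\mathbf e_{j+2})$.

Put $R_b(\ell)=h(b\mathbf 1,\ell)-h(b\mathbf 1,0)$.

**Lemma 5.1.** *If $h\in\mathcal H$, then $h(V,2)-R_3(2)-4\ge\min_{0\le x\le3}\,[h(x\mathbf 1,0)-2x]$.*

*Proof.* For $0\le\beta\le2$ let $\xi=(\mu,\nu,\mu,\nu)$, where $\mu=\min(\beta,1)$ and $\nu=\beta-\mu$. Set
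$$F_b(a,\ell)=h(a,\ell)-R_b(\ell)-\xi\cdot a,\qquad m=\min_x\,[h(x\mathbf 1,0)-2\beta x].$$
Let $\omega$ be the maximum of $m-F_3(V,2)$ over all $h$ and $\beta$. It is attained by the Arzelà–Ascoli theorem. The lemma is the case $\beta=1$ of the assertion that $\omega\le0$.

Suppose that $\omega>0$, and fix a maximizing pair $(h,\beta)$. By (H2),
$$h(a,\ell)-h(a,\ell')\ge R_b(\ell)-R_b(\ell')\qquad\text{if } a_0\le b,\ \ell'\le\ell. \tag{5.1}$$
Together with (H1), this shows that $m\le F_3(V,2)$ when $\beta$ is $0$ or $2$, by comparison with $x=0$ or $x=3$ respectively. Hence $0<\beta<2$.

Let $c=x\mathbf 1+sV$ with $c_0\le b$, and let $0<\kappa\le s$. The function
$$(a,\ell)\mapsto\kappa^{-1}h(c-\kappa V+\kappa a,\ 2s-2\kappa+\kappa\ell)$$
belongs to $\mathcal H$. By (5.1) it follows, for every value of $\beta$, that there is a point $c'=x'\mathbf 1+(s-\kappa)V$ with $x\le x'\le x+3\kappa$ and
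$$F_b(c',2s-2\kappa)\le F_b(c,2s)+\omega\kappa. \tag{5.2}$$
In particular,
$$F_b(c,2s)\ge m-\omega s. \tag{5.3}$$

*First we show that $m$ is attained at some $x\in[1/2,5/2]$.* The one-sided derivatives $\dot\xi$ of $\xi$ in $\beta$ satisfy $\dot\xi\cdot\mathbf 1=2$ and $2\le\dot\xi\cdot V\le4$.

Apply (5.2) with $c=V$, $b=3$, $\kappa=1/2$ and a slightly smaller $\beta$. Compare the result with (5.3) and with $F_3(V,2)=m-\omega$ for the original $\beta$. In the limit we obtain $c'=x'\mathbf 1+V/2$ with
$$F_3(c',1)=m-\omega/2,\qquad \dot\xi\cdot(c'-V)\le0 .$$
The inequality gives $0\le x'\le1$. Next apply (5.2) to $c'$, with $\kappa=1/2$ and a slightly larger $\beta$. In the same way we obtain a minimizer $x$ with $\dot\xi\cdot(x\mathbf 1-c')\ge0$. Thus $x'+1/2\le x\le x'+3/2$, as required.

*Next we extend (5.3).* Define
$$\Psi(a)=\begin{cases}(g_0+g_1)/4+g_2/2,& g_0\ge g_1\ge g_2,\\ g_0/2+(g_1+g_2)/4,& g_0\le g_1\le g_2.\end{cases}$$
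We claim that in both cases
$$F_b(a,2\max g_j)\ge m-\omega\Psi(a)\qquad\text{if }a_0\le b. \tag{5.4}$$
We treat decreasing gaps, using $j=0$ in (H3) and (H4). Increasing gaps are handled identically with the other values of $j$.

Suppose that $g_0=g_1\ge g_2+3\kappa$. Both $\xi\cdot a$ and $\Psi(a)$ equal their averages over the three points $a^{(i)}$. By (H4) and (5.1), $F_b+\omega\Psi$ at $a$ is at least its average over these points. They again have $g_0=g_1\ge g_2$, with $g_0$ reduced by $\kappa$. Iterate until all the gaps are within $3\kappa$ of each other, apply (5.3), and let $\kappa\to0$. This proves (5.4) when $g_0=g_1$.

If $g_0\ge g_1+3\kappa$, then (H3) and (5.1) give a point $a^v$ at which $F_b$ is no larger, since $\mu\le1$ and $\nu\ge0$. Nor is $\Psi$ larger there. Iterating and letting $\kappa\to0$ reduces matters to the previous case.

*Finally we apply (H2)* to $(V,2)$ and $(x\mathbf 1,2)$. With (5.1) and (5.4) this gives
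$$(m-\omega)+m\ge F_3(V\vee x\mathbf 1,2)+F_x(V\wedge x\mathbf 1,2)\ge2m-\omega\big[\Psi(V\vee x\mathbf 1)+\Psi(V\wedge x\mathbf 1)\big].$$
The quantities involved are as follows.

| range of $x$ | gaps of $V\vee x\mathbf 1$ | gaps of $V\wedge x\mathbf 1$ | sum of the $\Psi$ |
|---|---|---|---|
| $[0,1]$ | $(1,1,1-x)$ | $(0,0,x)$ | $1-x/4$ |
| $[1,2]$ | $(1,2-x,0)$ | $(0,x-1,1)$ | $3/4$ |
| $[2,3]$ | $(3-x,0,0)$ | $(x-2,1,1)$ | $(x+1)/4$ |

For $x\in[1/2,5/2]$ the sum is at most $7/8$. Thus $\omega\le7\omega/8$, a contradiction. ∎

*Proof of Proposition 4.1.* Suppose that the proposition fails along a sequence with $K\to\infty$ and $\eta_0\to0$. In this proof $\lesssim$, $O(\cdot)$ and "portion" refer to factors $K^{o(1)}$, and "determines" means up to $K^{o(1)}$ choices.

We may assume that $X$ is $K^{-3}$-separated, so that $\#X\le K^{13}$. By passing to a subset we may also assume the following.

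**(∗)** No family of balls with $\sum\rho_i^2\le K^{\varepsilon/2-5}\#\mathcal B$ covers a fraction $K^{-\varepsilon/4}$ of $X$.

For if every subset admitted such a family, removing these families repeatedly would give the required cover.

Let $Z$ be the set of pairs $(y,t)$ in the hypothesis, and put
$$L_0=y-\varphi y'',\qquad L_1=y'-\varphi y''',\qquad L_2=y'',\qquad L_3=y''' .$$
For constant $\varphi$ we have $L_j'=L_{j+1}$. The *cell* of type $(a,\ell)\in\mathcal D$ of a pair $(y,t)$ records three things:

- the time $t$;
- a *label*, which is $\varphi(y,t)$ rounded to precision $K^{-\ell}$;
- each $L_j(t)$, computed with this label and rounded to precision $K^{-a_j}$.

Let $K^{1+h_Z(a,\ell)+o(1)}$ be the number of cells meeting $Z$.

The conditions $\ell\ge a_0-a_2$ and $\ell\ge a_1-a_3$ ensure that refining the label does not change the shape of a cell. Consequently a cell of type $z$ determines the cells of all smaller types in $\mathcal D$, and cells of types $z,z'$ together determine the cell of type $z\vee z'$. Also, $h_Z$ is uniformly Lipschitz and satisfies (H1).

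Choose a dense sequence $z_i$ in $\mathcal D$, and replace $Z$ by a portion minimizing $\sum2^{-i}h_Z(z_i)$. One exists by a diagonal argument. Then all further portions have the same function $h=h_Z$.

Take $(y,t)$ uniformly in $Z$, and compute entropies to base $K$. The conditional entropy of a cell given $t$ is $h+o(1)$, since otherwise some portion would meet fewer cells. Submodularity of entropy now gives (H2).

Suppose that the gaps of $a$ are at most $s'$, and that $\ell=2s'$. Let $I$ be an interval of length $K^{-s'}$. By (4.1) and Taylor's formula, the cell of $y$ at one time of $I$ determines its cell at any other given time of $I$. We call this information the *class* of $(y,I)$. The mutual information of $y$ and $t$ is $o(1)$, so the class also has entropy $h(a,\ell)+o(1)$ given $I$. Below we take $s'=s-\kappa$.

*Verification of (H3).* Fix $\gamma>0$, and let $v$ range over a $\gamma$-net of $[0,\kappa]$. Delete the pairs whose class of type $(a^v,\ell)$ contains more than a fraction $K^{\gamma-h(a^v,\ell)}$ of $X$. They meet too few cells to form a portion.

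Choose $y,y',t$ independently and uniformly. By Cauchy–Schwarz, the probability that $(y,t)$ and $(y',t)$ belong to $Z$ and have the same cell of type $(a,\ell)$ is $\gtrsim K^{-h(a,\ell)}$.

Within a class of type $(a^0,\ell)$, rescale $I$ to $[0,1]$ and divide by $K^{\kappa-a_j}$. By the condition on the gaps, the difference of two functions $L_j$ becomes $x_0+x_1\tau+O(K^{-\kappa})$. Given $y$, the fraction of $y'$ with $|x|+K^{-\kappa}\approx K^{-v}$ is $\lesssim K^{C\gamma-h(a^v,\ell)}$. Each such $y'$ shares a cell with $y$ for a fraction $\lesssim K^{v-\kappa}$ of the times. Comparing the two bounds and letting $\gamma\to0$ gives (H3).

*Verification of (H4).* Condition throughout on $I$ and on the class of type $(a^{(0)},\ell)$, whose label we call $\varphi_0$. Subtract from $L_j$ a fixed member of the class, rescale $I$ to $[0,1]$, and divide by $K^{2\kappa-a_j}$. The result is
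$$x_0+x_1\tau+x_2\tau^2/2+O(K^{-2\kappa}),\qquad x=O(1).$$
Let $[x]_b$ denote $x$ at precision $K^{-b}$. The class of type $(a^{(i)},\ell)$ is equivalent to $[x]_{i\kappa}$.

Put $\psi=K^\ell(\varphi-\varphi_0)=O(1)$. The cell $W$ of type $(a,2s)$ is equivalent to the data
$$\tau,\qquad[\psi]_{2\kappa},\qquad[x\cdot(1,\tau,\tau^2/2-\psi)]_{2\kappa},\qquad[x\cdot(0,1,\tau)]_\kappa. \tag{5.5}$$
The fourth coordinate plays no role because the remaining gap is at most $s-3\kappa$. In terms of mutual information $\mathrm I$ and entropy $\mathrm H$, (H4) therefore says that
$$3\,\mathrm I([x]_{2\kappa};W)\ge\mathrm H([x]_\kappa)+\mathrm H([x]_{2\kappa})-o(1). \tag{5.6}$$

The two linear functionals in (5.5) have common kernel spanned by $(\tau^2/2+\psi,-\tau,1)$. Fix $y$, a plane through the origin, and $0<\gamma<\kappa$. We claim that this vector, and likewise $(1,\tau,\tau^2/2-\psi)$, is within $K^{-\gamma}$ of the plane for at most a fraction $O(K^{-\gamma/4})$ of the times.

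Indeed, the distance is $|b_0+b_1\tau+b_2(\tau^2/2\pm\psi)|$ with $|b|=1$, and it can be small only if $|b_1|+|b_2|\gtrsim1$. In that case $|b_1+b_2\tau|\ge K^{-\gamma/4}$ outside an interval of length $O(K^{-\gamma/4})$. By (4.1), $\psi$ is constant up to $O(K^{-\gamma})$ on each interval of length $K^{-\gamma/2}$. So each remaining such interval contributes length $O(K^{-3\gamma/4})$, which proves the claim.

Let $\zeta=\kappa/n$ with $n$ large, and put $x^i=[x]_{i\zeta}$ and $\Theta=[(\tau,\psi)]_\zeta$. Let $\pi_i^\Theta$ consist of both functionals if $i<n$, and of the first alone if $n\le i<2n$, with coefficients given by $\Theta$. Let $k_i$ be its rank. Given $x^i$, the cell $W$ determines $\Theta$ and $[\pi_i^\Theta x]_{(i+1)\zeta}$. The chain rule gives
$$\mathrm I(x^{2n};W)\ge\sum_i\mathrm H\big([\pi_i^\Theta x]_{(i+1)\zeta}\mid x^i,\Theta\big)-o(1). \tag{5.7}$$

Let $\Xi$ consist of three copies of $\Theta$, conditionally independent given $x^{2n}$. Outside an event of probability $o(1)$, the law of $t$ given $(y,I)$ has density $K^{o(1)}$. So by the claim, with probability $1-o(1)$ the three vectors of each kind have determinant at least $K^{-o(1)}$.

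Sum (5.7) over the three copies and condition on $\Xi$. Apply Shearer's inequality, in the coordinates given by these vectors. We obtain
$$3\,\mathrm I(x^{2n};W)\ge\sum_ik_i\,\mathrm H(x^{i+1}\mid x^i,\Xi)-o(1)\ge\mathrm H(x^n)+\mathrm H(x^{2n})-2\mathrm H(\Xi)-o(1).$$
Since $\mathrm H(\Xi)\le6\zeta+o(1)$, letting $n\to\infty$ proves (5.6).

We have shown that $h\in\mathcal H$, and clearly $R_3(2)\ge0$. Each triple accounts for $O(1)$ cells of type $(V,2)$, so $K^{1+h(V,2)}\lesssim\#\mathcal B$. By Lemma 5.1 there is an $x\in[0,3]$ with
$$K^{h(x\mathbf 1,0)}K^{-2x}\lesssim K^{-5}\#\mathcal B .$$
At a suitable time $t$, the cells of type $(x\mathbf 1,0)$ give $O(K^{h(x\mathbf 1,0)})$ balls of radius $K^{-x}$ covering a fraction $\gtrsim1$ of $X$. This contradicts (∗). ∎

## 6. Negative results and some problems

The hypotheses of Corollary 2.3 cannot simply be dropped. The metrics of [MS] are smooth and have Nikodym-type sets of dimension $2$. In those examples $Q$ vanishes to infinite order along a geodesic without vanishing identically, which each of our hypotheses forbids.

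Our exponent $p$ in (2.2) is not explicit, and it depends on $\varepsilon$. It cannot in general take the Euclidean value $3$. The chaotic example in [S, Section 5] has $|E|\approx\delta^{3/2}$, $\lambda\approx\delta^{1/4}$ and a level set of measure $\gtrsim\delta^{1/4}$, which forces $p\ge5-4\varepsilon$. We do not know whether one $p$ works for all $\varepsilon$, and we have not settled Sogge's question about the optimal $L^p$ bounds.

Finally, Lemma 2.5 uses the fact that the curves are the geodesics of a connection. It would be interesting to have an analogue of Proposition 2.4 for the general families of curves in [GGNSZ].
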